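\documentclass{amsart}
\usepackage{amssymb,amsmath,amscd}
\usepackage[margin=1.25in]{geometry}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cala}{\mathcal{A}}
\newcommand{\calc}{\mathcal{C}}
\newcommand{\cald}{\mathcal{D}}
\newcommand{\cale}{\mathcal{E}}
\newcommand{\calg}{\mathcal{G}}
\newcommand{\calh}{\mathcal{H}}
\newcommand{\cali}{\mathcal{I}}
\newcommand{\calk}{\mathcal{K}}
\newcommand{\call}{\mathcal{L}}
\newcommand{\calo}{\mathcal{O}}
\newcommand{\calu}{\mathcal{U}}
\newcommand{\calw}{\mathcal{W}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\Rel}{\mathbf{Rel}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\hot}{\mathbin{\hat\otimes}}
\newcommand{\cg}{{\langle g\rangle}}
\DeclareMathOperator*{\holim}{holim}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
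\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{Linear groups and the extension of cyclic classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kaminker and Tang proved that the cyclic cocycles defined by invariant forms on $U_n$ extend to the K-theory of the reduced crossed product of $C(U_n)$ by a subgroup of $U_n$. We prove that every continuous cyclic cocycle extends, and that the same holds for every smooth action of a linear group on a manifold. The action need not preserve a metric or a measure, the group need not have rapid decay, and the cocycle may have any growth and be supported on any conjugacy classes. We also show that the whole cyclic cohomology of their Hopf algebroid gives extendable classes for any unitary representation of any discrete group, faithful or not.
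\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let a discrete group $\Gamma$ act smoothly on a manifold $X$. A cyclic cocycle on the convolution algebra $C_c^\infty(\Gamma\ltimes X)$ defines a functional on the K-theory of that algebra. We say that the cocycle \emph{extends} if this functional factors through the map
\[
K_*(C_c^\infty(\Gamma\ltimes X))\longrightarrow K_*(C_0(X)\rtimes_r\Gamma).
\]
Deciding which cocycles extend is the analytic step in the cyclic approach to the Novikov conjecture; see \cite{Co1}, \cite{CM} and \cite[Question 7]{DS}.

Kaminker and Tang \cite{KT} considered a subgroup of $U_n$ acting on $U_n$ by translation. They constructed cyclic classes from a Hopf algebroid $\calh(U_n^\delta\ltimes U_n)$. Their Theorem 4.1 states that the classes coming from the $2^n$-dimensional space $H^*(U_n)^{U_n}$ extend.

We will prove that \emph{if $\Gamma$ is a subgroup of $GL_n(\F)$, for any field $\F$, and $X$ is any smooth $\Gamma$-manifold, then every continuous cyclic cocycle on $C_c^\infty(\Gamma\ltimes X)$ extends} (Theorem \ref{thm:extend}). The theorem also covers subgroups of virtually connected Lie groups, hyperbolic groups, mapping class groups and elementary amenable groups. In particular it applies to all effective isometric actions on closed manifolds. For an arbitrary group $G$ and homomorphism $G\to\Gamma$, the classes induced from $\Gamma$ extend to the reduced crossed product by $G$ (Theorem \ref{thm:pullback}). Thus all the Hopf cyclic classes of \cite{KT} extend, for every unitary representation. Some hypothesis on $\Gamma$ is needed, as we explain in the last section.

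The earlier extension theorems of this kind restrict the cocycle or the group. Connes \cite{Co1} treated the transverse fundamental class and Gelfand--Fuchs classes. Connes--Moscovici \cite{CM} and Jiang \cite{Ji} assumed rapid decay and polynomial growth. Delocalized cocycles on hyperbolic groups were treated in \cite{Pu,CWXY}. For linear groups, Guentner, Higson and Weinberger \cite{GHW} proved split injectivity of the Baum--Connes assembly map. This controls the values of a cocycle on index classes, but not on the rest of $K_*(C_c^\infty(\Gamma\ltimes X))$; see Remark \ref{rem:GHW}.

Our proof does not estimate the cocycle. We show that a K-theory class which vanishes in the $C^*$-algebra has zero Chern character, one conjugacy class at a time. At elements of infinite order the Chern character vanishes for every group and every coefficient algebra. This generalizes OpenAI's recent solution of the Bass trace conjecture \cite{O1}, whose strategy we follow, with a different proof of the geometric step. At elements of finite order we enlarge the coefficients by functions on a coset space, in the spirit of Higson \cite{Hi}. Finite decomposition complexity \cite{GTY} then forces the algebraic and the $C^*$-algebraic K-theory to agree. Finally, a nilpotence property of linear groups, which comes from the work of Alperin and Shalen \cite{AS}, shows that the enlargement loses no cyclic homology.

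\section{Cyclic homology of crossed products}\label{sec:cyclic}

This section fixes notation and describes the part of the cyclic complex attached to a conjugacy class. Algebras are complex and need not be unital. The symbol $\rtimes$ denotes the algebraic crossed product, so $C_c^\infty(\Gamma\ltimes X)=C_c^\infty(X)\rtimes\Gamma$. The reduced $C^*$-crossed product is written $\rtimes_r$.

\subsection{The Chern character}
For an algebra $R$ let $C_q(R)=R^{\otimes(q+1)}$, with the usual boundaries $b,b'$ and the signed cyclic permutation $t$. Connes' complex $C^\lambda(R)=C(R)/(1-t)$ has homology $HC_*(R)$. Up to sign, the periodicity operator $S$ is the product of the two connecting maps of the exact sequence
\begin{equation}\label{eq:four}
0\longrightarrow C^\lambda(R)\xrightarrow{1+t+\cdots+t^q}(C(R),b')\xrightarrow{1-t}(C(R),b)\longrightarrow C^\lambda(R)\longrightarrow0.
\end{equation}

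For $i\in\{0,1\}$ and $q\geq i$ of the same parity as $i$, there is a Chern character $\ch_q:K_i(R)\to HC_q(R)$, with $S\ch_{q+2}=\ch_q$ \cite{Lo}. A cyclic $q$-cocycle $\varphi$ pairs with $x\in K_i(R)$ to give $\varphi(\ch_q x)$. For an idempotent matrix $e$ with scalar part $e_0$, and an invertible matrix $w$ with scalar part $1$, the Chern characters are nonzero multiples of
\begin{equation}\label{eq:chern}
\tr\,(e-e_0)^{\otimes(q+1)}\qquad\text{and}\qquad \tr\,\big((w^{-1}-1)\otimes(w-1)\big)^{\otimes(q+1)/2}.
\end{equation}

We will use Weibel's homotopy K-theory $KH$, a functor from algebras to spectra \cite{We}. It commutes with filtered colimits, is invariant under passage to matrices, and takes extensions of algebras to fibration sequences. The Jones--Goodwillie character gives a natural map from $KH$ to periodic cyclic homology \cite[\S2]{CT}. Hence $\ch_q$ factors as $K_i(R)\to KH_i(R)\to HC_q(R)$, where the second arrow is induced by a natural map of spectra
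\begin{equation}\label{eq:chspec}
KH(R)\longrightarrow C^\lambda(R)[i-q].
\end{equation}
Here complexes are regarded as spectra, and $C[k]_j=C_{j-k}$.

\subsection{The summand of a conjugacy class}\label{sec:summand}
Let $\Gamma$ act on an algebra $\cala$. The complex $C^\lambda(\cala\rtimes\Gamma)$ is a direct sum over conjugacy classes, the tensor $a_0g_0\otimes\cdots\otimes a_qg_q$ belonging to the class of $g_0\cdots g_q$. The following description of the summands goes back to Burghelea \cite{Bu} and Nistor \cite{Ni}.

Fix $g\in\Gamma$, with centralizer $Z_g$, and put
\[
N=Z_g/\cg,\qquad V=\cg\backslash\Gamma .
\]
The group $N$ acts freely on $V$ on the left. Let $\tilde C_q=\cala^{\otimes(q+1)}\otimes\C[\Gamma^{q+1}]$, with the diagonal action of $Z_g$. Write its generators as $(a_0,x_0|\cdots|a_q,x_q)$. For $j<q$ let $d_j$ replace the two entries $a_j,x_j|a_{j+1},x_{j+1}$ by $a_ja_{j+1},x_j$. Put
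\[
t(a_0,x_0|\cdots|a_q,x_q)=(-1)^q\big(g^{-1}(a_q),g^{-1}x_q\,|\,a_0,x_0|\cdots|a_{q-1},x_{q-1}\big)
\]
and $d_q=(-1)^qd_0t$. The resulting operators $b$ and $b'$ are differentials, and
\[
b(1-t)=(1-t)b',\qquad t^{q+1}=g^{-1}.
\]
So $P=P(\cala)=(\tilde C/(1-t),b)$ is a complex of $\C N$-modules. The formula
\[
(a_0,x_0|\cdots|a_q,x_q)\longmapsto x_0^{-1}a_0x_1\otimes\cdots\otimes x_{q-1}^{-1}a_{q-1}x_q\otimes x_q^{-1}a_q\,gx_0
\]
identifies the $Z_g$-coinvariants of $\tilde C$ with the summand of $C(\cala\rtimes\Gamma)$ at the class of $g$. It therefore identifies the coinvariants $P_N$ with the corresponding summand of $C^\lambda(\cala\rtimes\Gamma)$. We write $\ch_q(x)_g\in H_q(P_N)$ for that component of $\ch_q(x)$.

For a nonempty finite set $\sigma\subset V$, let $P[\sigma]$ be spanned by the generators for which $\{x_0,\dots,x_q\}$ has image exactly $\sigma$. Then $P=\bigoplus_\sigma P[\sigma]$ as a graded vector space, and $P(\sigma)=\bigoplus_{\sigma'\subset\sigma}P[\sigma']$ is a subcomplex. The group $N$ permutes the summands with finite stabilizers. Hence each $P_q$ is a projective $\C N$-module.

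\section{Conjugacy classes of infinite order}\label{sec:infinite}

The aim of this section is the following theorem, which holds for all groups. The case $\cala=\C$, $q=0$ is the main theorem of \cite{O1}.

\begin{theorem}\label{thm:infinite}
Let a group $\Gamma$ act on an algebra $\cala$, and let $g\in\Gamma$ have infinite order. Then $\ch_q(x)_g=0$ for all $x\in K_i(\cala\rtimes\Gamma)$ and all $q$.
\end{theorem}

\subsection{Short simplices}
Let a group $N$ act freely on the vertex set $V$ of a connected graph of bounded degree, by graph automorphisms. Let $E$ be the complex of oriented chains of the full simplex on $V$, and $E(\sigma)$ the subcomplex supported on $\sigma\subset V$. Then $E$ is a projective resolution of $\C$ over $\C N$. Call a $k$-simplex \emph{short} if its vertices can be ordered so that $\sum_{j=1}^kd(v_{j-1},v_j)\leq2k$.

The next lemma is a cochain version of the sparse-chain vanishing theorem of \cite{O1}, which is proved there with separating filtrations. We use random Voronoi cells instead. The volume $1/k!$ plays the same role in both proofs.

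\begin{lemma}\label{lem:sparse}
For all large $k$, every class in $H^k(N;\C)$ is represented by an invariant cocycle $E_k\to\C$ which vanishes on all short simplices.
\end{lemma}

\begin{proof}
Choose $D\geq2$ larger than the degree of the graph, so that balls of radius $r$ have at most $D^r$ points. Put $h=13\log D$. Let $(\omega_y)_{y\in V}$ be independent real random variables with $\mathbb P(\omega_y>s)=\exp(-e^{hs})$. For a finitely supported probability measure $\mu$ on $V$ put
\[
\ell_y(\mu)=\sum_v\mu(v)\,d(v,y).
\]
Let $|\sigma|$ denote the set of probability measures on a finite set $\sigma$.

\emph{Step 1: ties are rare.} Let $\sigma=(v_0,\dots,v_k)$ be short, and let $Y$ be the ball of radius $6k$ about $v_0$. Say that $\sigma$ \emph{has a tie} if, for some $\mu\in|\sigma|$, the minimum of $\ell_y(\mu)+\omega_y$ over $y\in Y$ is attained at $k+1$ or more points.

Use the coordinates
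\[
\mu=\delta_{v_0}+\sum_{j=1}^ks_j(\delta_{v_j}-\delta_{v_{j-1}}),\qquad 1\geq s_1\geq\cdots\geq s_k\geq0,
\]
in which $|\sigma|$ has volume $1/k!$. For distinct $y_0,\dots,y_k\in Y$, consider the affine map
\[
|\sigma|\times\R\to\R^{k+1},\qquad(\mu,s)\mapsto\big(s-\ell_{y_l}(\mu)\big)_{0\leq l\leq k}.
\]
We have $|\partial\ell_y/\partial s_j|\leq d(v_{j-1},v_j)$, and the product of these $k$ distances is at most $2^k$. By Hadamard's inequality, the Jacobian has absolute value at most $J=2^k(k+1)^{(k+1)/2}$.

The points $y_0,\dots,y_k$ give a tie exactly when $(\omega_{y_l})_l$ is the image of some $(\mu,s)$ and $\omega_y\geq s-\ell_y(\mu)$ for the other $y\in Y$. Put $\lambda_y=e^{h(s-\ell_y(\mu))}$ and $\Lambda=\sum_{y\in Y}\lambda_y$. By the change of variables formula, this has probability at most
\[
J\iint h^{k+1}\lambda_{y_0}\cdots\lambda_{y_k}\,e^{-\Lambda}\,ds\,d\mu .
\]
(If the map is singular, the probability is zero.) The sum of $\lambda_{y_0}\cdots\lambda_{y_k}$ over all $(k+1)$-element subsets of $Y$ is at most $\Lambda^{k+1}/(k+1)!$. For fixed $\mu$ we have $ds=d\Lambda/(h\Lambda)$. So $\sigma$ has a tie with probability at most
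\[
\frac{J}{k!}\cdot\frac{h^k}{k+1}\leq(2eh)^{k+1}(k+1)^{-(k+1)/2}.
\]

\emph{Step 2: an invariant measure without ties.} Let $B_v$ be the event that $|\omega_v|>k$, or that some short ordered $k$-simplex starting at $v$ has a tie. There are at most $(2D)^{2k}$ such simplices, and $\mathbb P(|\omega_v|>k)\leq2D^{-13k}$. Put $\eta=D^{-12k}$. By Step 1, $\mathbb P(B_v)\leq\eta/e$ for all large $k$. Also $B_v$ shares variables with at most $\eta^{-1}-1$ other events.

For a finite system of events with these two bounds, Moser and Tardos \cite[Theorem 1.2]{MT} prove the following. If one repeatedly selects an event which occurs and resamples its variables, then each event is selected at most $\eta/(1-\eta)$ times on average.

We run this procedure equivariantly on the infinite system; compare \cite{Be}. In each round, give the events fresh independent uniform priorities. Resample every occurring event whose priority is smaller than that of all other occurring events with which it shares a variable. The events resampled in one round have disjoint sets of variables. The history of $B_v$ during any fixed number of rounds depends on only finitely many events, so the bound above applies to it. Thus, almost surely, each event is resampled finitely often and each variable is eventually constant. No $B_v$ occurs in the limit. Otherwise it would occur in all late rounds, and it would have the smallest priority among its neighbors in infinitely many of them. The law of the limit is an $N$-invariant probability measure $\pi$ on the set of $\omega$ for which no $B_v$ occurs.

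\emph{Step 3: a chain map.} Fix such an $\omega$ and a nonempty finite set $\sigma\subset V$. Let $W_y$ be the set of $\mu\in|\sigma|$ at which $y$ minimizes $\ell_y(\mu)+\omega_y$ over all of $V$. Since $|\omega_y|\leq k$, the set $W_y$ is empty unless $d(y,\sigma)\leq\operatorname{diam}\sigma+2k$. The $W_y$ are closed and convex and cover $|\sigma|$. Their nerve $L_\omega(\sigma)$ is therefore a finite contractible subcomplex of the full simplex on $V$. It increases with $\sigma$. If $\sigma$ is a short $k$-simplex, all minimizers lie within $6k$ of $v_0$. As there is no tie, $\dim L_\omega(\sigma)<k$.

For an oriented simplex $\sigma$, define $T_\omega\sigma$ inductively as the chain in $L_\omega(\sigma)$ of least $\ell^2$-norm with boundary $T_\omega\partial\sigma$. In degree zero we require augmentation $1$ instead. For each $\sigma$, the map $\omega\mapsto T_\omega\sigma$ is measurable and takes finitely many values. So $T=\int T_\omega\,d\pi(\omega)$ is an equivariant chain map $E\to E$ which preserves the augmentation and kills all short $k$-simplices. It is equivariantly homotopic to the identity. If $u$ is any invariant $k$-cocycle, then $u\circ T$ is the required representative of its class.
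\end{proof}

\subsection{Periodicity}
We return to the notation of Section \ref{sec:summand}, with $g$ of infinite order. The first assertion below is essentially due to Nistor \cite{Ni}.

\begin{lemma}\label{lem:euler}
There is a class $\chi\in H^2(N;\C)$, regarded as a morphism $\C\to\C[2]$ in the derived category of $\C N$, such that $1_P\otimes\chi$ induces $\pm S$ on $H_*(P_N)$. Suppose that $u:E_{2m}\to\C$ is an invariant cocycle representing $\chi^m$. Then $\pm S^m$ is induced by a chain map $P\to P[2m]$ which kills $P[\sigma]$ whenever $u$ vanishes on $E_{2m}(\sigma)$.
\end{lemma}

\begin{proof}
Consider an exact sequence $0\to L^1\to L^0\to P\to0$ of complexes of $\C Z_g$-modules such that $1-g^{-1}$ is injective on $L^0$. The snake lemma for $1-g^{-1}$ gives an exact sequence of complexes of $\C N$-modules
\begin{equation}\label{eq:snake}
0\to P\to L^1/(1-g^{-1})\to L^0/(1-g^{-1})\to P\to0 .
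\end{equation}
This defines a morphism $P\to P[2]$ in the derived category. The morphism does not depend on $L^0$, since two choices both receive maps from their fiber product over $P$.

Define $\chi$ by applying this construction to the augmentation $\C Z_g\to\C$. The choice $L^0=P\otimes\C Z_g$ shows that our morphism is $\pm1_P\otimes\chi$. We may also choose
\[
0\to(\tilde C,b')\xrightarrow{1-t}(\tilde C,b)\to P\to0 .
\]
Indeed $1-g^{-1}=(1+t+\cdots+t^q)(1-t)$ is injective on $\tilde C_q$, because $g$ has infinite order. With this choice the first map in \eqref{eq:snake} is $1+t+\cdots+t^q$, and all terms are projective over $\C N$. The $N$-coinvariants of \eqref{eq:snake} are the summand of \eqref{eq:four} at $g$. This proves the first assertion.

Next we construct an equivariant chain map $\Delta:P\to P\otimes E$ which is a section of the augmentation $P\otimes E\to P$ and satisfies $\Delta P(\sigma)\subset P(\sigma)\otimes E(\sigma)$. The map $P(\sigma)\otimes E(\sigma)\to P(\sigma)$ is surjective with acyclic kernel. So if $\Delta$ is defined below degree $q$, each $p\in P_q[\sigma]$ has a lift in $P(\sigma)\otimes E(\sigma)$ with boundary $\Delta bp$. Choose these lifts linearly for one $\sigma$ in each orbit, average over its finite stabilizer, and translate. Now $(1\otimes u)\Delta$ represents $1_P\otimes\chi^m$ and has the stated property.
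\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:infinite}]
The class $x$ is defined over a finitely generated subgroup, so we may assume that $\Gamma$ is finitely generated. Choose a finite symmetric generating set $\Sigma$ containing all group elements which occur in a representative $e$, or $w^{\pm1}$, of $x$. Join $v\in V$ to $vs$ for $s\in\Sigma$. This gives a connected graph of bounded degree on which $N$ acts freely.

Take an even $k\geq q$ so large that Lemma \ref{lem:sparse} applies. By \eqref{eq:chern}, the class $\ch_{q+k}(x)_g$ is represented by a sum of generators with $x_j^{-1}x_{j+1}\in\Sigma$. Each lies in some $P[\sigma]$ where $\sigma$ is the vertex set of a walk of length at most $q+k\leq2k$. Every $k$-simplex of such a $\sigma$ is short. Represent $\chi^{k/2}$ by a cocycle vanishing on short simplices. Lemma \ref{lem:euler} then gives
\[
\ch_q(x)_g=S^{k/2}\ch_{q+k}(x)_g=0.\qedhere
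\]
\end{proof}

\section{K-theory of dense subalgebras}\label{sec:dense}

Here we exhibit algebraic crossed products which have the same K-theory as their $C^*$-completions.

\subsection{A relative theory}
Let $\calk$ and $\call^1$ be the compact and the trace class operators. We use the following facts; see \cite[\S6]{CT}, \cite{Cor} and \cite{Ph}. For locally multiplicatively convex Fr\'echet algebras $L$ there is a natural map $KH_*(L)\to K_*^{\rm top}(L)$, compatible with the usual maps from $K_0$ and $K_1$. It is an isomorphism if $L$ is a stable $C^*$-algebra, or a projective tensor product $L'\hot\call^1$. Also, $K_*^{\rm top}$ of a $C^*$-algebra agrees with that of any dense Fr\'echet subalgebra closed under holomorphic functional calculus. In particular, the spectrum $\bK(A)=KH(A\otimes\calk)$ represents the usual K-theory of a $C^*$-algebra $A$.

By a \emph{pre-$C^*$-algebra} we mean a $*$-algebra $R$ with a $C^*$-seminorm. Morphisms are contractive $*$-homomorphisms, and $\bar R$ is the Hausdorff completion. A rank one projection gives a natural map $R\to\bar R\otimes\calk$. Let $\Rel(R)$ be the homotopy fiber of
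\[
KH(R)\longrightarrow\bK(\bar R).
\]
We call $R$ \emph{K-complete} if $\Rel(R)\simeq0$.

The functor $\Rel$ commutes with filtered colimits, where a colimit carries the limit of the seminorms. Finite direct sums of matrix algebras over K-complete algebras are K-complete. If $R=\cali^0+\cali^1$ is a sum of two $*$-ideals, then
\begin{equation}\label{eq:MV}
\begin{CD}
\Rel(\cali^0\cap\cali^1)@>>>\Rel(\cali^0)\\
@VVV@VVV\\
\Rel(\cali^1)@>>>\Rel(R)
\end{CD}
\end{equation}
is a homotopy pushout. This follows from excision for $KH$ and for $\bK$. For $\bK$, note that the closures of the two ideals have sum $\bar R$, and that their intersection is the closure of $\cali^0\cali^1$, hence of $\cali^0\cap\cali^1$.

Let $\cala$ be a dense invariant $*$-subalgebra of a $\Gamma$-$C^*$-algebra $A$. Crossed products of $\cala$ will carry the reduced norm. Call $\cala$ \emph{admissible} if $\cala\rtimes H$ is K-complete for every finite subgroup $H\subset\Gamma$. For a $\Gamma$-set $Y$, let $\calo(Y)$ be the algebra of functions $Y\to\C$ with finite range, with the supremum norm.

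\begin{lemma}\label{lem:admissible}
\leavevmode
\begin{enumerate}
\item If $X$ is a smooth $\Gamma$-manifold and $B$ is a $C^*$-algebra with trivial action, then $C_c^\infty(X,B\hot\call^1)\subset C_0(X)\otimes B\otimes\calk$ is admissible.
\item If $\cala$ is admissible, so is $\cala\otimes\calo(Y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $H$ be a finite subgroup. For a relatively compact $H$-invariant open set $U\subset X$, let $C_U^\infty$ be the nuclear Fr\'echet algebra of smooth functions vanishing outside $U$. The crossed product in (1) is the directed union of the algebras $((C_U^\infty\hot B)\rtimes H)\hot\call^1$. Each is dense and closed under holomorphic functional calculus in $C_0(U,B\otimes\calk)\rtimes H$. So each is K-complete by the facts recalled above.

For (2), write $\calo(Y)$ as a directed union of finite dimensional $H$-invariant $*$-subalgebras $\C^\Omega$. Each $(\cala\otimes\C^\Omega)\rtimes H$ is a finite sum of matrix algebras over algebras $\cala\rtimes H'$ with $H'\subset H$.
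\end{proof}

\subsection{Finite decomposition complexity}
We recall the definition from \cite{GTY}. Let $\mathfrak D_0$ consist of the uniformly bounded families of metric spaces. For an ordinal $\beta>0$, a family $\calu$ belongs to $\mathfrak D_\beta$ if for every $r$ there are $\beta'<\beta$ and $\calu'\in\mathfrak D_{\beta'}$ with the following property. Each $U\in\calu$ can be written as
\[
U=\bigcup_jU^0_j\ \cup\ \bigcup_jU^1_j,\qquad U^l_j\in\calu',\qquad d(U^l_j,U^l_{j'})>r\quad(j\neq j').
\]
A space $Y$ has \emph{finite decomposition complexity} (FDC) if $\{Y\}$ lies in some $\mathfrak D_\beta$.

Let $\Gamma$ be finitely generated and $F\subset\Gamma$ a finite subgroup. Give $Y=\Gamma/F$ the metric $d(y,y')=\min\{|\gamma|:\gamma y=y'\}$. Inversion identifies $Y$ isometrically with the quotient $F\backslash\Gamma$ of the left invariant word metric. The argument for the next proposition is modelled on the controlled Mayer--Vietoris arguments of \cite{RTY,GWY}.

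\begin{proposition}\label{prop:fdc}
If $Y$ has FDC and $\cala$ is admissible, then $\cald=(\cala\otimes\calo(Y))\rtimes\Gamma$ is K-complete.
\end{proposition}

\begin{proof}
Write $a\in\cald$ as $\sum a_\gamma\gamma$ with $a_\gamma:Y\to\cala$. Its \emph{support} is the set of pairs $(y,\gamma^{-1}y)$ with $a_\gamma(y)\neq0$. Its \emph{propagation} is the largest distance between the two points of such a pair. The support of a product lies in the composite of the supports. For a family $\calw$ of pairwise disjoint subsets of $Y$, let $\cald(\calw)$ be the $*$-subalgebra of elements supported in $\bigcup_{W\in\calw}W\times W$. Write $\mathcal N_s(U)$ for the closed $s$-neighborhood of $U$. We prove the following by induction on $\beta$.
\begin{itemize}
\item[$(*)$] Let $\calu\in\mathfrak D_\beta$ be a family of subsets of $Y$, and let $c\geq0$. If $\calw$ is a disjoint family and each $W\in\calw$ lies in $\mathcal N_c(U)$ for some $U\in\calu$, then $\cald(\calw)$ is K-complete.
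\end{itemize}
The proposition is the case $\calu=\calw=\{Y\}$.

\emph{The case $\beta=0$.} The members of $\calw$ have at most $k$ points, for some $k$. Let $\Sigma\subset\Gamma$ be a finite symmetric set containing $1$. Let $\calg_\Sigma$ be the subgroupoid of $\Gamma\ltimes Y$ generated by the arrows $y\to\gamma y$ with $\gamma\in\Sigma$ and both ends in one member of $\calw$. Let $\cald_\Sigma$ consist of the $a$ such that $a_\gamma(y)=0$ unless the arrow $\gamma:\gamma^{-1}y\to y$ is in $\calg_\Sigma$. Then $\cald(\calw)$ is the directed union of the $\cald_\Sigma$.

At most $k|F|$ arrows of $\calg_\Sigma$ start at any point, so each arrow is a product of at most $k|F|$ generators. Hence only finitely many elements of $\Gamma$ occur in $\calg_\Sigma$. Choose a base point $y$ in each orbit of $\calg_\Sigma$. Its \emph{type} is the pair $(T,H)$, where $T\subset\Gamma$ is the set of labels of the arrows starting at $y$, and $H\subset T$ is the isotropy group. There are finitely many types.

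Let $Y_0$ be the set of base points of one type, and let $\gamma_1,\dots,\gamma_p$ represent $T/H$. The sets $\gamma_jY_0$ are disjoint and $H$ fixes $Y_0$ pointwise. The formula
\[
f\otimes e_{jj'}\otimes ah\longmapsto\gamma_j(a\otimes f)h\gamma_{j'}^{-1}
\]
identifies $\calo(Y_0)\otimes M_p(\cala\rtimes H)$ with the part of $\cald_\Sigma$ over the orbits of this type. It is isometric, because it remains an injective $*$-homomorphism when $\cala$ is replaced by $A$. So $\cald_\Sigma$ is a finite direct sum of such algebras. These are K-complete, since $\calo(Y_0)$ is a directed union of finite dimensional $*$-subalgebras.

\emph{The inductive step.} For each $W\in\calw$ fix $U\in\calu$ with $W\subset\mathcal N_c(U)$. For each integer $r\geq1$, decompose $\calu$ at scale $2(c+r)$ into pieces $U^l_j$. For $0\leq s\leq r$ and $l=0,1$, let $\calw^l_{r,s}$ be the family of all the sets $W\cap\mathcal N_{c+s}(U^l_j)$. It is a disjoint family. By the inductive hypothesis the algebras
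\[
\cald^0_r=\cald(\calw^0_{r,r}),\qquad\cald^1_r=\cald(\calw^1_{r,r}),\qquad\cald^0_r\cap\cald^1_r
\]
are K-complete. The third belongs to the family of pairwise intersections.

For pre-$C^*$-algebras $R_r$, let $[R_r]$ be the algebra of bounded sequences modulo eventually zero sequences, with the seminorm $\limsup\|a_r\|$. For spectra $\mathbf E_r$, let $[\mathbf E_r]$ be the homotopy colimit over $r_0$ of $\prod_{r\geq r_0}\mathbf E_r$. Its homotopy groups are $\prod\pi_*\mathbf E_r/\bigoplus\pi_*\mathbf E_r$. Since $\Rel$ commutes with filtered colimits, the coordinate projections give a natural map $\Rel([R_r])\to[\Rel(R_r)]$.

Let $\cale\subset[\cald(\calw)]$ consist of the sequences of uniformly bounded propagation. Let $\cali^l\subset\cale$ consist of those for which there is an $s$ with $a_r\in\cald(\calw^l_{r,s})$ for all large $r$. Multiplication by a sequence of propagation $\rho$ replaces $s$ by $s+\rho$, so $\cali^l$ is a $*$-ideal. Let $f_r\in\calo(Y)$ be the characteristic function of the union of $\calw^0_{r,0}$. If $(a_r)\in\cale$ has propagation $\rho$, then for $r\geq\rho$
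\[
f_ra_r\in\cald(\calw^0_{r,\rho}),\qquad(1-f_r)a_r\in\cald(\calw^1_{r,\rho}).
\]
Thus $\cale=\cali^0+\cali^1$. Moreover $\cali^l\subset[\cald^l_r]$.

It follows that the homotopy pushout \eqref{eq:MV} for $\cale$ maps to the commutative square with corners
\[
[\Rel(\cald^0_r\cap\cald^1_r)],\qquad[\Rel(\cald^0_r)],\qquad[\Rel(\cald^1_r)],\qquad[\Rel(\cald(\calw))].
\]
The first three of these are contractible. Hence $\Rel(\cale)\to[\Rel(\cald(\calw))]$ is null-homotopic. But constant sequences lie in $\cale$, and the composite
\[
\Rel(\cald(\calw))\to\Rel(\cale)\to[\Rel(\cald(\calw))]
\]
is the diagonal, which is injective on homotopy groups. Therefore $\Rel(\cald(\calw))\simeq0$.
\end{proof}

\section{Conjugacy classes of finite order}\label{sec:finite}

We now pass from the coefficients $\cala\otimes\calo(Y)$ back to $\cala$. For an amenable group an invariant mean would do this. In general we use a nilpotence property in its place.

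\subsection{A nilpotence property}
Let $\nu(\Gamma)$ be the least $m\geq1$ with the following property, or $\infty$ if there is none. For every subgroup $H\subset\Gamma$, every $\C H$-module $M$, and every $u\in H^1(H;M)$ which vanishes on all amenable subgroups of $H$, we have $u^m=0$ in $H^m(H;M^{\otimes m})$. Amenable groups have $\nu=1$. The next lemma is a standard argument of Quillen \cite{Qu}.

\begin{lemma}\label{lem:quillen}
Let $\Gamma$ act on a contractible simplicial complex $L$ of dimension $d$, and suppose that all simplex stabilizers have $\nu\leq m$. Then $\nu(\Gamma)\leq m(d+1)$.
\end{lemma}

\begin{proof}
Let $H$ and $u$ be as in the definition. In the barycentric subdivision, the open stars of the barycenters of the $j$-simplices are disjoint. So $EH\times_HL\simeq BH$ is covered by $d+1$ open sets, each homotopy equivalent to a disjoint union of classifying spaces of stabilizers. The class $u^m$ vanishes on each of these sets. Hence its $(d+1)$-st power vanishes.
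\end{proof}

The following proof adapts the method of Alperin and Shalen \cite{AS}.

\begin{proposition}\label{prop:linear}
If $\Gamma$ is finitely generated and has a homomorphism to $GL_n(\F)$ with amenable kernel, then $\nu(\Gamma)<\infty$.
\end{proposition}

\begin{proof}
After increasing $n$ we may assume that the image lies in $SL_n(R)$, where $R$ is a finitely generated ring with fraction field $\F$. In characteristic zero, Noether normalization makes $R[1/s]$ finite over $R_0=\Z[1/s][t_1,\dots,t_d]$ for some integer $s\geq1$. In characteristic $p$, it makes $R$ finite over $R_0=\F_p[t_1,\dots,t_d]$.

On the fraction field of $R_0$ take the valuation given by minus the total degree, if $d>0$. In characteristic zero take also the Gauss valuations at the primes dividing $s$. These have finitely many extensions $v$ to $\F$, all discrete. Suppose that $a\in R$ has $v(a)\geq0$ for all these $v$. The coefficients of its minimal polynomial lie in $R_0$ and are integral for the chosen valuations, so they lie in $\Z$ or $\F_p$. Thus $a$ belongs to the integral closure $\mathfrak o$ of the prime ring in $\F$. This is the ring of integers of a number field, or a finite field.

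For each $v$, the group $\Gamma$ acts on the Bruhat--Tits building of $SL_n(\F)$. This is a contractible complex of dimension $n-1$, and each simplex stabilizer preserves a lattice. We apply Lemma \ref{lem:quillen} to these buildings in turn. It remains to bound $\nu(H)$ uniformly for the subgroups $H\subset\Gamma$ which preserve a lattice for every $v$. The characteristic polynomials of the elements of such an $H$ have coefficients in $\mathfrak o$.

Let $W$ be the $\F$-span of the matrix coefficients of the exterior powers $\bigwedge^j\F^n$, regarded as functions on $H$. Then $\dim W\leq4^n$. Let $M\subset W$ be the group of $\mathfrak o$-valued functions in $W$. Evaluation at $\dim W$ suitable points embeds $M$ in $\mathfrak o^{\dim W}$. So $M$ is finite, or free abelian of rank bounded independently of $H$.

The group $H$ acts on $M$ by translation, and $M$ contains the coefficients of the characteristic polynomial. Hence the kernel $U$ of this action maps to unipotent matrices. By Kolchin's theorem its image is nilpotent, so $U$ is amenable. The quotient $H/U$ is finite, or embeds in $GL_r(\Z)$ with $r$ independent of $H$. In the first case $\nu(H)=1$. In the second, $H$ acts with amenable stabilizers on an invariant triangulation of the space of positive definite forms on $\R^r$. Lemma \ref{lem:quillen} gives $\nu(H)\leq r^2+1$.
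\end{proof}

\subsection{Vanishing of the Chern character}

\begin{proposition}\label{prop:finite}
Let $\Gamma$ be finitely generated with $\nu(\Gamma)<\infty$, and let $\cala\subset A$ be admissible. Suppose that $g\in\Gamma$ has finite order and that $\cg\backslash\Gamma$ has FDC. If $x\in K_i(\cala\rtimes\Gamma)$ maps to zero in $K_i(A\rtimes_r\Gamma)$, then $\ch_q(x)_g=0$ for all $q$.
\end{proposition}

\begin{proof}
Put $m=\nu(\Gamma)$ and $Y=\Gamma/\cg$. For $T\subset\{1,\dots,m\}$ let
\[
R_T=(\cala\otimes\calo(Y)^{\otimes T})\rtimes\Gamma .
\]
The unit of $\calo(Y)$ makes these into a commutative cube with $R_\emptyset=\cala\rtimes\Gamma$. By Lemma \ref{lem:admissible}(2) and Proposition \ref{prop:fdc}, $R_T$ is K-complete for $T\neq\emptyset$.

The set $N=Z_g/\cg$ is a $Z_g$-invariant subset of $Y$, on which $g$ acts trivially. Since $\calo(N)$ is commutative, the formula
\[
(a_0\otimes f_0,x_0|\cdots|a_q\otimes f_q,x_q)\longmapsto(a_0,x_0|\cdots|a_q,x_q)\otimes(f_0\cdots f_q)|_{N^T}
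\]
defines an equivariant chain map $P(\cala\otimes\calo(Y)^{\otimes T})\to P\otimes\calo(N)^{\otimes T}$, where $P=P(\cala)$. It is natural in $T$. Composing with \eqref{eq:chspec} and the projection to the summand at $g$ gives a commutative diagram
\begin{equation}\label{eq:cube}
\begin{CD}
\bK(\bar R_\emptyset)@<<<KH(R_\emptyset)@>>>P_N[i-q]\\
@VVV@VVV@VV{\iota}V\\
\displaystyle\holim_{T\neq\emptyset}\bK(\bar R_T)@<{\simeq}<<\displaystyle\holim_{T\neq\emptyset}KH(R_T)@>>>\displaystyle\holim_{T\neq\emptyset}\big(P\otimes\calo(N)^{\otimes T}\big)_N[i-q].
\end{CD}
\end{equation}
The left square shows that $x$ maps to zero under the middle vertical arrow. So $\iota_*\ch_q(x)_g=0$, and it remains to prove that $\iota_*$ is injective.

Let $Q=\calo(N)/\C$ and $I=Q[-1]$. In the derived category of $\C N$, the extension
\begin{equation}\label{eq:mean}
0\to\C\to\calo(N)\to Q\to0
\end{equation}
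gives a morphism $\varepsilon:I\to\C$ which exhibits $I$ as the fiber of $\C\to\calo(N)$. As $P$ is a complex of projectives in nonnegative degrees, $(P\otimes-)_N$ is defined on the derived category. Up to the shift, the fiber of $\iota$ is $(P\otimes I^{\otimes m})_N$, and it maps to $P_N$ by $1\otimes\varepsilon^{\otimes m}$.

Let $u\in H^1(N;Q^*)$ be the class of \eqref{eq:mean}. The morphism $\varepsilon^{\otimes m}$ is an element of $H^m(N;(Q^{\otimes m})^*)$, and up to sign it is the image of $u^m$. An invariant mean splits \eqref{eq:mean} over any amenable subgroup of $Z_g$. By the choice of $m$, the inflation of $u^m$ to $Z_g$ is zero. Since $\cg$ is finite, inflation is an isomorphism for $\C N$-modules. Hence $\varepsilon^{\otimes m}=0$, and $\iota_*$ is injective.
\end{proof}

\section{Extension of cyclic classes}\label{sec:extend}

In this section we combine the preceding results. Let $\calc$ be the class of groups in which every finitely generated subgroup $\Gamma_0$ satisfies two conditions:
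\begin{itemize}
\item[(a)] $F\backslash\Gamma_0$ has FDC for every finite cyclic subgroup $F\subset\Gamma_0$;
\item[(b)] $\nu(\Gamma_0)<\infty$.
\end{itemize}

\begin{proposition}\label{prop:class}
The class $\calc$ contains all linear groups over any field, all subgroups of virtually connected Lie groups, all elementary amenable groups, all hyperbolic groups, and the mapping class groups of compact surfaces.
\end{proposition}

\begin{proof}
Kasprowski, Nicas and Rosenthal \cite{KNR} define a property, regular FDC, which implies FDC and passes to quotients by finite groups of isometries. It holds for spaces of finite asymptotic dimension. By \cite[Corollary 1.2]{KNR}, which builds on \cite{GTY}, it holds for countable groups of the first three kinds. Groups of the last two kinds have finite asymptotic dimension; see \cite{Ro,BBF}. This gives (a).

Proposition \ref{prop:linear} gives (b) for linear groups. It also applies to subgroups of virtually connected Lie groups, since the adjoint representation has virtually abelian kernel. Condition (b) is trivial for amenable groups. In the remaining cases, apply Lemma \ref{lem:quillen} to a Rips complex or to Teichm\"uller space, where the stabilizers are amenable.
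\end{proof}

\begin{theorem}\label{thm:kernel}
Let $\Gamma\in\calc$ and let $\cala\subset A$ be admissible. Then every $\ch_q$ vanishes on the kernel of $K_i(\cala\rtimes\Gamma)\to K_i(A\rtimes_r\Gamma)$. Consequently every cyclic cocycle on $\cala\rtimes\Gamma$ extends to $K_*(A\rtimes_r\Gamma)$.
\end{theorem}

\begin{proof}
Both K-groups are direct limits over the finitely generated subgroups of $\Gamma$. So an element $x$ of the kernel comes from the kernel for one such subgroup, and we may assume that $\Gamma$ is finitely generated. Each component of $\ch_q(x)$ vanishes, by Theorem \ref{thm:infinite} or by Proposition \ref{prop:finite}. The pairing with a cocycle therefore descends to the image of $K_i(\cala\rtimes\Gamma)$ in $K_i(A\rtimes_r\Gamma)$. It extends to the whole group because $\C$ is divisible.
\end{proof}

A cyclic cocycle $\varphi$ on $C_c^\infty(X)\rtimes\Gamma$ is \emph{continuous} if $\varphi(f_0g_0,\dots,f_qg_q)$ is jointly continuous in the $f_j$, for fixed $g_j$ and for $f_j$ supported in a fixed compact set. Let $B$ be a unital $C^*$-algebra with a tracial state. Then $B\hot\call^1$ has a bounded trace $\tau$. The formula
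\[
(\varphi\#\tau)\big((f_0\otimes e_0)g_0,\dots,(f_q\otimes e_q)g_q\big)=\varphi(f_0g_0,\dots,f_qg_q)\,\tau(e_0\cdots e_q)
\]
defines, by continuity, a cyclic cocycle on $C_c^\infty(X,B\hot\call^1)\rtimes\Gamma$.

\begin{theorem}\label{thm:extend}
Let $\Gamma$ be a linear group, or any group in $\calc$, acting smoothly on a manifold $X$. Then every continuous cyclic cocycle $\varphi$ on $C_c^\infty(\Gamma\ltimes X)$ extends to $K_*(C_0(X)\rtimes_r\Gamma)$. More generally, the pairing of $\varphi\#\tau$ with $K_*(C_c^\infty(X,B\hot\call^1)\rtimes\Gamma)$ extends to $K_*((C_0(X)\otimes B)\rtimes_r\Gamma)$.
\end{theorem}

\begin{proof}
The second statement follows from Lemma \ref{lem:admissible}(1), Theorem \ref{thm:kernel} and the stability of K-theory. For the first, take $B=\C$ and pull back along $f\mapsto f\otimes p$, where $p$ is a rank one projection.
\end{proof}

Now let $G$ be any discrete group, acting on $X$ through a homomorphism $\alpha:G\to\Gamma$. Define a cocycle on $C_c^\infty(G\ltimes X)$ by
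\[
\alpha^\sharp\varphi(f_0g_0,\dots,f_qg_q)=\begin{cases}\varphi(f_0\alpha(g_0),\dots,f_q\alpha(g_q))&\text{if }g_0\cdots g_q=1,\\0&\text{otherwise.}\end{cases}
\]
On the cocycles which Connes \cite[III.2.$\delta$]{Co2} attaches to equivariant cohomology classes, $\alpha^\sharp$ corresponds to the pullback of classes.

\begin{theorem}\label{thm:pullback}
If $\Gamma\in\calc$ and $\varphi$ is continuous, then $\alpha^\sharp\varphi$ extends to $K_*(C_0(X)\rtimes_rG)$, for every $G$ and every $\alpha$.
\end{theorem}

\begin{proof}
Let $B=C^*_r(G)$, with its canonical trace and the trivial action of $\Gamma$. Define a homomorphism
\[
\delta:C_c^\infty(X)\rtimes G\to C_c^\infty(X,B)\rtimes\Gamma,\qquad\delta(fg)=(f\otimes g)\,\alpha(g).
\]
The reduced completion of the target is the spatial tensor product $(C_0(X)\rtimes_r\Gamma)\otimes C_r^*(G)$. Let $(\pi,U)$ be a faithful representation of $C_0(X)\rtimes_r\Gamma$, and $\lambda$ the regular representation of $G$. By Fell's absorption principle, the covariant pair $(\pi\otimes1,(U\circ\alpha)\otimes\lambda)$ is equivalent to the regular representation induced from $\pi$. So $\delta$ extends to $C_0(X)\rtimes_rG$. The pullback of $\varphi\#\tau$ along $\delta\otimes p$ is $\alpha^\sharp\varphi$, and Theorem \ref{thm:extend} completes the proof.
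\end{proof}

The characteristic map $c$ of \cite{KT} sends the Hopf cyclic cohomology of $\calh(U_n^\delta\ltimes U_n)$ to classes of continuous cocycles on $C_c^\infty(U_n^\delta\ltimes U_n)$ supported at the identity. For injective $\alpha$, the map $\hat\chi$ of that paper is $\alpha^\sharp\circ c$. Since $U_n^\delta$ is linear, we obtain the following improvement of \cite[Theorem 4.1]{KT}.

\begin{corollary}\label{cor:hopf}
Let $\alpha:G\to U_n$ be a representation of a discrete group.
\begin{enumerate}
\item For every class $\xi\in HC^*(\calh(U_n^\delta\ltimes U_n))_{n^2}$, the class $\alpha^\sharp c(\xi)$ extends to $K_*(C(U_n)\rtimes_rG)$.
\item If $\alpha$ is faithful, every class in the continuous periodic cyclic cohomology of $C_c^\infty(G\ltimes U_n)$ extends.
\end{enumerate}
\end{corollary}

\begin{remark}
The isometry group of a closed Riemannian manifold is a compact Lie group. So for effective isometric actions on closed manifolds, Theorem \ref{thm:extend} removes both the rapid decay and the growth hypothesis from Jiang's theorem \cite{Ji}. When $X$ is a point, it shows that every group cocycle on a linear group is extendable in the sense of Connes and Moscovici \cite{CM}, and that every delocalized cyclic cocycle extends as well. This includes groups without rapid decay, such as $SL_3(\Z)$.
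\end{remark}

\begin{remark}\label{rem:GHW}
Split injectivity of the assembly map \cite{GHW}, together with the index theorem, gives a functional on $K_*(C_0(X)\rtimes_r\Gamma)$ which agrees with the cocycle of an equivariant cohomology class on all indices of elliptic operators. Lipschitz cohomology \cite{CGM} gives results of the same type. To deduce Theorem \ref{thm:extend} in this way, one would need to know that the K-theory of the algebraic crossed product is spanned by indices. That is a surjectivity statement of Farrell--Jones type, and to our knowledge it is open for linear groups. The injectivity theorems of \cite{RTY,Ka} do not supply it. On the other hand, the homotopy invariance of higher signatures which follows from Corollary \ref{cor:hopf}, as in \cite[\S7]{KT}, already follows from \cite{GHW}. We claim no new case of the Novikov conjecture.
\end{remark}

\section{Concluding remarks}

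One would like Theorem \ref{thm:extend} to hold for every group. A recent counterexample rules this out, even for $X=U_n$. The preprint \cite{O2} constructs a finitely generated group $G$ containing $\Z^2$ with two properties. Some class $\kappa\in H^2(G;\C)$ restricts nontrivially to $\Z^2$, and the Bott class $\beta\in K_0(C^*_r\Z^2)$ maps to zero in $K_0(C_r^*G)$. Only the next proposition depends on that preprint.

\begin{proposition}
Let this group $G$ act trivially on $U_n$. Then some continuous cyclic $3$-cocycle on $C_c^\infty(G\ltimes U_n)$ does not extend.
\end{proposition}

\begin{proof}
First let $n=1$, and let $u,v$ generate $\Z^2$. The line bundle of degree one on the two-torus is obtained from two arcs of $U_1$ by gluing with $1$ and $u$. So it is given by a projection $e\in M_2(C^\infty(U_1)[u^{\pm1}])$. Put
\[
x=[ev+1-e]-[v]\in K_1(C^\infty(U_1)\otimes\C G).
\]
In the K-theory of the three-torus, this expression is the product of $\beta$ with a generator of $K^1(U_1)$. Hence $x$ maps to zero in $K_1(C(U_1)\otimes C_r^*G)$.

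Let $\varphi$ be the cup product of the cocycle $\int f_0\,df_1$ with the cyclic cocycle of $\kappa$. On $C^\infty(U_1)\otimes\C\Z^2$ it is cohomologous to a nonzero multiple of the fundamental cocycle of the three-torus. So it pairs nontrivially with $x$ and does not extend. For general $n$, pull $x$ back by $\det:U_n\to U_1$, and compose $\varphi$ with restriction to $U_1\subset U_n$.
\end{proof}

Thus faithfulness cannot be dropped from Corollary \ref{cor:hopf}(2), although it is not needed in (1). We have not been able to decide whether Theorem \ref{thm:extend} holds for all groups which embed coarsely in Hilbert space, or even for all amenable groups. By Theorem \ref{thm:infinite}, only the conjugacy classes of finite order are at issue.

\end{document}
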